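\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\br}{Br}
\DeclareMathOperator{\gal}{Gal}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\rad}{\mathrm{rad}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\title{Unirationality of conic bundles over fields with finitely many square classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Boughattas proved that a regular conic bundle over $\PP^1_k$ whose non-split fibres lie over rational points is unirational when $k$ is quasi-finite of characteristic different from $2$. We show that, given a rational point, it is enough for $k$ to have finitely many square classes, whatever its cohomological dimension. When the absolute Galois group of $k$ is finitely generated, we also allow non-split fibres over points of any degree, provided that they are split by $2$-power radicals of elements of $k$. For infinite $k$, we prove that rational points are Zariski dense with no condition on the fibres. Over finite fields, we obtain unirationality for fibrations in arbitrary homogeneous spaces of connected linear groups.
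\end{abstract}

\section{Introduction}

Let $k$ be a field of characteristic different from $2$. A $k$-variety is \textit{unirational} if it is dominated by a projective space over $k$. As in \cite[Definition 1.1]{Bou}, a \textit{regular conic bundle} is a proper flat morphism $f:X\to\PP^1_k$, with $X$ integral and regular, whose geometric fibres are conics and whose generic fibre is smooth. We write $B$ for the finite set of closed points of $\PP^1_k$ with non-split fibre. The fibre over $s\in B$ has a minimal splitting field $\kappa(s)(\sqrt{a_s})$, where $a_s\in\kappa(s)^\times$. The following problem goes back to Iskovskikh \cite{Isk}.

\begin{quest}\label{qIsk}
Does $X(k)\neq\emptyset$ imply that $X$ is unirational?
\end{quest}

Over an arbitrary $k$, the answer is positive when $B$ has degree at most $7$, the last case being due to Kollár and Mella \cite{KM}. For arbitrary $B$, it is positive over real closed, Henselian and pseudo-algebraically closed fields, by work of Iskovskikh, Yanchevski\u{\i} and Voronovich (see \cite{Yan} and \cite[\S1]{Bou}). These fields are \textit{large}: a smooth connected variety with one rational point has a dense set of them. For smooth $X$ over any large field, a positive answer follows from Kollár's deformation method \cite{Kol}. Mestre treated finite fields whose cardinality is large in terms of $\deg B$ (see \cite[\S1]{Bou}).

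Our starting point is \cite[Theorem 1.5]{Bou}. It concerns \textit{$2$-quasi-finite} fields, that is, perfect fields with absolute Galois group $\prod_{p\in S}\ZZ_p$ for a set of primes $S$ containing $2$. Over such a field, it asserts that $X$ is unirational if $B$ consists of rational points, at most one point of degree $2$ and at most one further point of odd degree. The proof uses both that $k$ has exactly two square classes and that $k$ has cohomological dimension one. We replace the first property by a finiteness assumption, and we remove the second.

\begin{defi}
Let $k^{\rad}$ be the Galois extension of $k$ generated by all $2^n$-th roots of all elements of $k$, for all $n$. A point $s\in B$ is \textit{radical} if $a_s$ is a square in the compositum $\kappa(s)k^{\rad}$.
\end{defi}

A point is radical as soon as $a_s$ can be chosen in $k$. In particular, rational points are radical. Our main result is the following.

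\begin{thm}\label{main}
Let $k$ be a field of characteristic different from $2$ and $f:X\to\PP^1_k$ a regular conic bundle with $X(k)\neq\emptyset$. Assume that $k$ and the fields $\kappa(s)$, for $s\in B$, have finitely many square classes, and that the following condition holds:
\begin{enumerate}[label=(R)]
\item\label{condR} \textit{All points of $B$ are radical, with the possible exception of one point of degree $2$.}
\end{enumerate}
Then $X$ is unirational.
\end{thm}

This contains \cite[Theorem 1.5]{Bou}. Indeed, over a $2$-quasi-finite field every conic has a rational point and every finite extension has two square classes. A nonsquare of $k$ stays a nonsquare in extensions of odd degree, so every point of $B$ of odd degree is radical. Here are the main new cases.

\begin{cor}\label{cor}
Let $k$ be a field of characteristic different from $2$ and $f:X\to\PP^1_k$ a regular conic bundle with $X(k)\neq\emptyset$.
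\begin{enumerate}[label=(\alph*)]
\item If $k^\times/k^{\times2}$ is finite and $B\subset\PP^1(k)$, then $X$ is unirational. If $k$ is also infinite, there is a dominant map $\PP^2_k\dashrightarrow X$ of degree at most $[k^\times:k^{\times2}]$, however large $B$ is.
\item Assume that the absolute Galois group of $k$ is topologically finitely generated. If $f$ has a section over a multiquadratic extension of $k$, then $X$ is unirational. If $k$ contains all $2$-power roots of unity, a section over an abelian extension is enough.
\end{enumerate}
\end{cor}

For example, (b) applies to the surfaces $y^2-az^2=P(x)$, for any $a\in k^\times$ and any nonzero polynomial $P$, over the fixed field of any finite set of automorphisms of $\overline{\mathbf{Q}}$. Junker and Koenigsmann \cite{JK} conjecture that infinite fields with finitely generated absolute Galois group are large. As far as we know this is open, so the results over large fields cannot be invoked here.

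As in the work of Mestre and Boughattas, we look for a cover $\varphi:\PP^1_k\to\PP^1_k$ which kills the Brauer class of the generic fibre. For infinite $k$, we kill its residues by a tower of Kummer covers, whose branch points are chosen by the pigeonhole principle. When the cohomological dimension exceeds one, this leaves a constant class. To make it vanish, the branch points must be taken at every stage among the points whose fibre has a rational point. The next theorem, which needs no condition on $B$, provides enough such points.

\begin{thm}\label{density}
Let $k$ be an infinite field of characteristic different from $2$ with finitely many square classes, and $f:X\to\PP^1_k$ a regular conic bundle. If $X(k)$ is nonempty, then it is Zariski dense in $X$.
\end{thm}

The closest earlier result is due to Im and Larsen \cite{IL}. They applied the Hales--Jewett theorem to the colouring of a field by square classes, in order to find points on hyperelliptic curves with rational Weierstrass points. We borrow this idea, which controls the values of split polynomials. The additional step is Lemma \ref{hensel}: modulo the Kaplansky radical of $k$, this control extends to all polynomials.

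Over a finite field the pigeonhole argument is not available. We use a different construction of covers, which works in every characteristic and for a much wider class of fibres. By a \textit{homogeneous space} over a field $K$ we mean a nonempty smooth $K$-variety with an action of a smooth connected affine $K$-group that is transitive on geometric points. The stabilisers are arbitrary.

\begin{thm}\label{homog}
Let $\FF$ be a finite field and $X\to\PP^1_{\FF}$ a dominant morphism of integral varieties whose generic fibre is birational to a homogeneous space. Then $X$ is unirational.
\end{thm}

Smooth conics are homogeneous spaces, so this covers the finite case of Theorem \ref{main}, which is \cite[Question 1.3]{Bou} in odd characteristic. It also applies to norm equations $N_{E/\FF(x)}(z)=g(x)$, for any finite separable extension $E/\FF(x)$ and any $g\neq0$, and to homogeneous spaces with non-solvable finite stabilisers.

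We have not been able to remove condition \ref{condR} over infinite fields. In particular, we leave open the following case of Question \ref{qIsk}, for which Theorem \ref{density} gives only the density of rational points.

\begin{quest}
Let $k$ be a field of characteristic different from $2$ with finitely generated absolute Galois group. Is every regular conic bundle over $\PP^1_k$ with a rational point unirational?
\end{quest}

\subsection*{Outline of the paper}

Section \ref{secPrelim} collects facts on residues and on square classes. Section \ref{secCrit} gives a unirationality criterion with no assumption on the cohomological dimension, followed by the proof of Theorem \ref{density}. In Section \ref{secMain} we construct the Kummer covers and prove Theorem \ref{main} and Corollary \ref{cor}. Section \ref{secFinite}, which is independent of the others, contains the proof of Theorem \ref{homog}.

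\section{Preliminaries}\label{secPrelim}

In Sections \ref{secPrelim} to \ref{secMain}, all fields have characteristic different from $2$.

\subsection{Notations and residues}

A \textit{cover} is a nonconstant morphism $\PP^1_k\to\PP^1_k$. We write $(a,b)$ for the Brauer class of a quaternion algebra. It is bilinear in $a$ and $b$, and it vanishes exactly when $b$ is a value of the form $y^2-az^2$.

A class $\alpha\in\br(k(x))[2]$ has a residue $r_s(\alpha)\in\kappa(s)^\times/\kappa(s)^{\times2}$ at each closed point $s$ of $\PP^1_k$. Let $B(\alpha)$ be the finite set of points where the residue is nontrivial. At a rational point $x_0\notin B(\alpha)$, the class has a value $\alpha(x_0)\in\br(k)$. We put
\[
\Sigma(\alpha)=\{x_0\in\PP^1(k)\setminus B(\alpha):\alpha(x_0)=0\}.
\]
We use three standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} If $\varphi$ is a cover and $\varphi(t)=s$, then $r_t(\varphi^*\alpha)$ is the image of $r_s(\alpha)^{e(t/s)}$, where $e(t/s)$ is the ramification index \cite[Proposition 1.4.7]{CTS}.
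\item\label{F2} If $B(\alpha)=\emptyset$, then $\alpha$ comes from $\br(k)$ \cite[\S6.9]{GS}.
\item\label{F3} If $\alpha$ is the class of the generic fibre of a regular conic bundle, then $B(\alpha)=B$ and $r_s(\alpha)$ is the class of $a_s$ \cite[Proposition 2.5]{Bou}.
\end{enumerate}

\subsection{Fields with finitely many square classes}

\begin{lem}\label{permanence}
Let $L$ be a field with finitely many square classes and $N$ a power of $2$. Then $L^\times/L^{\times N}$ is finite. If $y^N\in L^\times$, then $L(y)$ has finitely many square classes.
\end{lem}
\begin{proof}
Each group $L^{\times2^i}/L^{\times2^{i+1}}$ is a quotient of $L^\times/L^{\times2}$, which gives the first claim. For a quadratic extension $L'/L$, inclusion and norm give an exact sequence
\[
L^\times/L^{\times2}\longrightarrow L'^\times/L'^{\times2}\longrightarrow L^\times/L^{\times2},
\]
see \cite[Chapter VII, \S3]{Lam}. So $L'$ has finitely many square classes. The splitting field of $T^N-y^N$ over $L$ is Galois of $2$-power degree. Hence its subextension $L(y)/L$ is a tower of quadratic extensions, and the second claim follows.
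\end{proof}

The Hales--Jewett theorem \cite{HJ} states that for a nonempty finite set $S$ and an integer $r$, there is an $n$ such that every colouring of $S^n$ with $r$ colours has a monochromatic combinatorial line. Such a line is obtained by fixing the coordinates outside a nonempty set $I\subset\{1,\dots,n\}$ and letting those in $I$ take a common value running through $S$. The following consequence is of a well-known type (see \cite{BS} and \cite{IL}).

\begin{lem}\label{thick}
Let $k$ be an infinite field with finitely many square classes. For every $c\in k^\times$ and every finite set $S\subset k$, there exists $w\in k$ such that $w+S\subset ck^{\times2}$.
\end{lem}
\begin{proof}
We may assume that $|S|\geq2$. Let $C\subset k^\times$ be a set of representatives of the square classes, and put $S'=\bigcup_{c'\in C}c'S$. Colour $k$ by square classes, with an extra colour for $0$. Let $n$ be given by the Hales--Jewett theorem for $S'$ and $|C|+1$ colours. As $k$ is infinite, there are $\lambda_1,\dots,\lambda_n\in k$ with no vanishing nonempty subsum. Give $(s_i)\in S'^n$ the colour of $\sum\lambda_is_i$.

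A monochromatic line yields $\lambda\in k^\times$ and $\mu\in k$ such that $\mu+\lambda S'$ is monochromatic. This set has at least two elements, so it lies in $dk^{\times2}$ for some $d\in k^\times$. Choose $c'\in C$ with $d/(\lambda c')\in ck^{\times2}$. Then $w=\mu/(\lambda c')$ has the required property.
\end{proof}

\section{A unirationality criterion}\label{secCrit}

\subsection{Pointed classes}

\begin{defi}
A class $\alpha\in\br(k(x))[2]$ is \textit{pointed} if it is split by some $k$-embedding of $k(x)$ in $k((z))$.
\end{defi}

\begin{lem}\label{pointed}
If $\Sigma(\alpha)\neq\emptyset$, then $\alpha$ is pointed. If $k$ is infinite, the class of the generic fibre of a regular conic bundle with $X(k)\neq\emptyset$ is pointed.
\end{lem}
\begin{proof}
For the first claim, complete $k(x)$ at a point of $\Sigma(\alpha)$ and use that $\br(k[[z]])=\br(k)$. For the second, let $P\in X(k)$ and choose the coordinate so that $f(P)=0$. The completed local ring of $X$ at $P$ is $k[[z_1,z_2]]$, and $f^*x$ is a nonzero element of its maximal ideal. A general substitution $z_i\mapsto c_iz$, with $c_i\in k$, does not kill $f^*x$. It defines an embedding $k(x)\subset k((z))$ and a $k((z))$-point of the generic fibre.
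\end{proof}

The next statement is the easy direction of Enriques' criterion. It plays the role of \cite[Theorem 3.1]{Bou}, with pointedness in place of the hypothesis on cohomological dimension.

\begin{prop}\label{criterion}
Let $f:X\to\PP^1_k$ be a regular conic bundle with generic class $\alpha$, and let $\varphi$ be a cover such that:
\begin{enumerate}[label=(\roman*)]
\item the class $\varphi^*\alpha$ is pointed;
\item for all $s\in B$ and $t\in\varphi^{-1}(s)$, the element $a_s$ is a square in $\kappa(t)$.
\end{enumerate}
Then there is a dominant map $\PP^2_k\dashrightarrow X$ of degree $\deg\varphi$.
\end{prop}
\begin{proof}
By (ii), \ref{F1} and \ref{F3}, all residues of $\varphi^*\alpha$ are trivial. So this class is constant by \ref{F2}. Since $\br(k)\to\br(k((z)))$ is injective, it is zero by (i). The generic fibre of the base change of $f$ by $\varphi$ is therefore a projective line. Its function field is purely transcendental over $k$ and has degree $\deg\varphi$ over $k(X)$.
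\end{proof}

\subsection{Values of polynomials modulo the Kaplansky radical}

The \textit{Kaplansky radical} \cite{Kap} of $k$ is the subgroup
\[
R(k)=\{r\in k^\times:(a,r)=0\text{ for all }a\in k^\times\}.
\]
It contains $k^{\times2}$. Over a Henselian field, a polynomial with constant term $1$ takes square values near $0$. The following lemma is our substitute for this fact.

\begin{lem}\label{hensel}
Let $k$ be a field with finitely many square classes, and let $P\in k[y]$ satisfy $P(0)=1$. There is a finite set $E\subset k$ with the following property: if $\varepsilon\in k$ and $1-e\varepsilon\in k^{\times2}$ for all $e\in E$, then $P(\varepsilon)\in R(k)$.
\end{lem}
\begin{proof}
We argue by induction on $d=\deg P$, the case $d=0$ being clear. Let $a$ run through a set of representatives of the nontrivial square classes. Choose $e_a\in k^\times$ so that
\[
U_a=(1-e_ay)(1-y)^{d-1}
\]
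has the same leading coefficient as $(1-a)P$. Define $V_a\in k[y]$ by
\begin{equation}\label{decomp}
(1-a)P=U_a-aV_a.
\end{equation}
Then $\deg V_a<d$ and $V_a(0)=1$. Let $E$ consist of $1$, the elements $e_a$, the inverses of the roots of $P$ in $k$, and the sets attached by induction to the polynomials $V_a$. This is a finite set.

Let $\varepsilon$ be as in the statement. Then $P(\varepsilon)\neq0$, $U_a(\varepsilon)\in k^{\times2}$ and $V_a(\varepsilon)\in R(k)$. By (\ref{decomp}), the element $(1-a)P(\varepsilon)$ is a value of the form $y^2-aV_a(\varepsilon)z^2$. Therefore
\[
0=\bigl(aV_a(\varepsilon),(1-a)P(\varepsilon)\bigr)=\bigl(a,(1-a)P(\varepsilon)\bigr)=\bigl(a,P(\varepsilon)\bigr),
\]
where the last equality uses $(a,1-a)=0$. This holds for every nontrivial square class $a$, so $P(\varepsilon)\in R(k)$.
\end{proof}

\subsection{Proof of Theorem \ref{density}}

\begin{prop}\label{infinite}
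Let $k$ be an infinite field with finitely many square classes. If $\alpha\in\br(k(x))$ is a pointed quaternion class, then $\Sigma(\alpha)$ is infinite.
\end{prop}
\begin{proof}
An embedding $k(x)\subset k((z))$ which splits $\alpha$ is centred at a rational point of $\PP^1_k$. After a change of coordinate, this point is $\infty$. The image of $x$ is then $cz^{-i}(1+O(z))$, with $c\in k^\times$ and $i\geq1$. Write
\[
\alpha=\bigl(ux^mG(1/x),\ vx^nH(1/x)\bigr),
\]
with $u,v\in k^\times$ and $G,H\in k[y]$ such that $G(0)=H(0)=1$.

Elements of $1+zk[[z]]$ are squares. By bilinearity and the relation $(z,z)=(-1,z)$, we get in $\br(k((z)))$
\[
0=(uc^mz^{-im},\ vc^nz^{-in})=(uc^m,vc^n)+(d,z)
\]
for some $d\in k^\times$. Taking residues shows that $d$ is a square. Hence
\begin{equation}\label{leading}
(uc^m,vc^n)=0\quad\text{in }\br(k).
\end{equation}

Let $E$ be a finite set containing $0$ and the sets attached to $G$ and $H$ by Lemma \ref{hensel}. Suppose that $x_0\in k$ satisfies
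\begin{equation}\label{near}
x_0-e\in ck^{\times2}\quad\text{for all }e\in E.
\end{equation}
Then $x_0\in ck^{\times2}$, and $1-e/x_0\in k^{\times2}$ for all $e\in E$. So $G(1/x_0)$ and $H(1/x_0)$ lie in $R(k)$. In particular, both entries of the symbol $\alpha$ are units at $x_0$, and $\alpha(x_0)=(uc^m,vc^n)$. By (\ref{leading}), we have $x_0\in\Sigma(\alpha)$.

Let $S\subset k$ be any finite set. Lemma \ref{thick}, applied to $\{s-e:s\in S,\ e\in E\}$, gives $w\in k$ such that every element of $w+S$ satisfies (\ref{near}). Thus $|\Sigma(\alpha)|\geq|S|$, and $\Sigma(\alpha)$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
Let $\alpha$ be the class of the generic fibre. By Lemma \ref{pointed} and Proposition \ref{infinite}, the set $\Sigma(\alpha)$ is infinite. Over all but finitely many of its points, the fibre of $f$ is a smooth conic with trivial Brauer class, that is, a copy of $\PP^1_k$. The rational points of these fibres are dense in $X$.
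\end{proof}

\section{Proof of the main results}\label{secMain}

\subsection{Some Kummer covers of $\PP^1_k$}

\begin{lem}\label{kummer}
Let $k$ be an infinite field with finitely many square classes and $\alpha\in\br(k(x))$ a pointed quaternion class. Let $Z$ be a finite set of closed points of $\PP^1_k$ whose residue fields have finitely many square classes. Let $N$ be a power of $2$ and $b_1,\dots,b_m\in k^\times$. Then there is a cover $\varphi$ of degree $N^m$ such that:
\begin{enumerate}[label=(\roman*)]
\item the class $\varphi^*\alpha$ is pointed;
\item for every $t\in\varphi^{-1}(Z)$, each $b_i$ is an $N$-th power in $\kappa(t)$.
\end{enumerate}
\end{lem}
\begin{proof}
We argue by induction on $m$, taking the identity for $m=0$. Choose the coordinate so that $\infty\notin Z$, and let $\theta_s\in\kappa(s)$ be the value of $x$ at $s\in Z$. Consider the map
\[
\Sigma(\alpha)\setminus(Z\cup\{\infty\})\longrightarrow\prod_{s\in Z}\kappa(s)^\times/\kappa(s)^{\times N},\qquad x_0\longmapsto(\theta_s-x_0)_s.
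\]
Its source is infinite by Proposition \ref{infinite}, and its target is finite by Lemma \ref{permanence}. So two distinct points $x_1,x_2$ have the same image. Write $(\theta_s-x_1)/(\theta_s-x_2)=w_s^N$ with $w_s\in\kappa(s)^\times$.

Let $\psi$ be the cover of degree $N$, with coordinate $y$ on its source, given by
\[
y^N=b_1\,\frac{x-x_1}{x-x_2}.
\]
Since $\psi(0)=x_1\in\Sigma(\alpha)$, we have $0\in\Sigma(\psi^*\alpha)$. So the quaternion class $\psi^*\alpha$ is pointed. The fibre of $\psi$ over $s\in Z$ has equation $(y/w_s)^N=b_1$. Each of its residue fields is therefore generated over $\kappa(s)$ by an $N$-th root of $b_1$, and has finitely many square classes by Lemma \ref{permanence}.

The induction hypothesis now applies to $\psi^*\alpha$, to $\psi^{-1}(Z)$ and to $b_2,\dots,b_m$. It gives a cover $\varphi'$, and we take $\varphi=\psi\circ\varphi'$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

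If $k$ is finite, Theorem \ref{homog} applies, because a smooth conic is homogeneous under a form of $\mathrm{PGL}_2$. Assume that $k$ is infinite. The class $\alpha$ of the generic fibre is pointed by Lemma \ref{pointed}.

We first define a cover $\psi$ which deals with the exceptional point. If all points of $B$ are radical, let $\psi$ be the identity. Otherwise, let $s_0$ be the non-radical point, which has degree $2$. By Proposition \ref{infinite}, we may choose the coordinate so that $\infty\in\Sigma(\alpha)$. Let $\theta$ be the value of $x$ at $s_0$, and write $a_{s_0}=u\theta+v$ with $u,v\in k$. Here $u\neq0$, as $s_0$ is not radical. Let $\psi$ be the double cover $y^2=ux+v$. Then $a_{s_0}$ is a square in the residue field of the point above $s_0$. Moreover $\psi(\infty)=\infty$, so that $\infty\in\Sigma(\psi^*\alpha)$.

In both cases $\psi^*\alpha$ is pointed. By Lemma \ref{permanence}, the residue fields of the points of $Z=\psi^{-1}(B)$ have finitely many square classes.

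Since $B$ is finite, there are a power $N$ of $2$ and elements $b_1,\dots,b_m\in k^\times$ such that the splitting field $M$ of the polynomials $T^N-b_i$ has the following property: $a_s$ is a square in $\kappa(s)M$ for every radical $s\in B$. We may assume that $b_1=-1$. A root of $T^N+1$ is a primitive $2N$-th root of unity. Hence every extension of $k$ in which all the $b_i$ are $N$-th powers contains $M$.

Apply Lemma \ref{kummer} to $\psi^*\alpha$, to $Z$ and to the $b_i$, and let $\varphi'$ be the resulting cover. The residue field of every point of $\varphi'^{-1}(Z)$ contains $M$. So $\varphi=\psi\circ\varphi'$ satisfies both conditions of Proposition \ref{criterion}, and $X$ is unirational.\qed

\subsection{Proof of Corollary \ref{cor}}

In case (a), unirationality follows from Theorem \ref{main}. Suppose that $k$ is infinite, and let $b_1,\dots,b_m$ represent a basis of $k^\times/k^{\times2}$. Lemma \ref{kummer}, with $Z=B$ and $N=2$, gives a cover of degree $2^m=[k^\times:k^{\times2}]$ to which Proposition \ref{criterion} applies.

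In case (b), open subgroups of a finitely generated profinite group are finitely generated. So every finite extension of $k$ has finitely many square classes. Suppose that $f$ has a section over a finite abelian extension $M/k$. Then the generic class vanishes over $M(x)$, and taking residues shows that $a_s$ is a square in $\kappa(s)M$ for all $s\in B$. Let $M_2$ be the largest subextension of $M/k$ of $2$-power degree. As $[\kappa(s)M:\kappa(s)M_2]$ is odd, $a_s$ is already a square in $\kappa(s)M_2$. Under either hypothesis of (b), Kummer theory gives $M_2\subset k^{\rad}$. So all points of $B$ are radical, and Theorem \ref{main} applies.\qed

\section{Fibrations in homogeneous spaces over finite fields}\label{secFinite}

Let $\FF$ be a field with $q$ elements, of any characteristic $p$. Degrees of points and of elements of $\overline{\FF}$ are taken over $\FF$. We prove Theorem \ref{homog} by building a tower of rational function fields over $\FF$ whose union has dimension at most one.

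\subsection{Covers with divisible local degrees}

\begin{prop}\label{finitecover}
Let $Z$ be a finite set of closed points of $\PP^1_{\FF}$, none of which is rational, and let $n\geq1$. There is a cover $\varphi$ such that every point of $\varphi^{-1}(Z)$ has degree divisible by $n$.
\end{prop}

The idea is to move the points of $Z$ by an additive polynomial, to positions where a power map increases their degrees. The following lemma takes care of the other points in the fibres of that additive polynomial.

\begin{lem}\label{dirichlet}
Let $n>1$ be a power of a prime $\ell\neq p$, let $m\geq1$, and let $v$ be a unit of $\FF[T]/(T^m-1)$. There is an irreducible polynomial $P\neq T$ in the class $v$ whose roots have multiplicative order divisible by $n$.
\end{lem}
\begin{proof}
Let $C/\FF(T)$ be the Carlitz cyclotomic extension attached to $T^m-1$. It has Galois group $(\FF[T]/(T^m-1))^\times$ and constant field $\FF$. It is unramified at each monic irreducible $P$ prime to $T^m-1$, with Frobenius the class of $P$ \cite[Chapter 12]{Ros}.

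Let $D=\FF(\mu_n)(T^{1/\ell})$, a Galois extension of $\FF(T)$. Its largest subextension unramified at $T=0$ is the constant extension $\FF(\mu_n)(T)$. So $C$ and $D$ are linearly disjoint. By Chebotarev's theorem, there is a monic irreducible $P\neq T$ whose Frobenius is $v$ in $C$ and is a nontrivial element of $\gal(D/\FF(\mu_n)(T))$ in $D$. The field $\FF[T]/(P)$ then contains $\mu_n$, and $T$ is not an $\ell$-th power in it. Hence $n$ divides the order of $T$ in this field.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finitecover}]
We argue by induction on $n$, the case $n=1$ being trivial. Both the absence of rational points and the divisibility of degrees persist under pullback by further covers. We may therefore assume that $n$ is a power of a prime $\ell$. By the case of $\ell-1$, we may also assume that $\ell-1$ divides the degree of every point of $Z$.

Let $S\subset\overline{\FF}\setminus\FF$ be the set of geometric points of $Z$. Choose a power $Q$ of $q$ such that $S\subset\FF_Q$ and $2n$ divides $[\FF_Q:\FF]$.

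If $\ell=p$, take $\varphi(t)=t^Q-t$. A solution of $t^Q=t+\theta$, with $\theta\in S$, has degree $p$ over $\FF_Q$. Its degree over $\FF$ thus has larger $p$-adic valuation than $[\FF_Q:\FF]$, and is divisible by $n$.

Assume now that $\ell\neq p$. Put $e=Q-1$ and, for a large integer $j$, put
\[
S_j=\{y\in\overline{\FF}:y^{e^j}\in S\}\subset\mu_{e^{j+1}}.
\]
Let $T$ act on $\overline{\FF}$ as the $Q$-th power map $\sigma$. This makes $\overline{\FF}$ an $\FF[T]$-module.

\medskip
\textit{Step 1: the module generated by an element of $S_j$.} As $Q$ is a square, $e$ is odd or divisible by $4$. It follows that $Q=1+e$ generates the group of classes congruent to $1$ modulo $e$ in $(\ZZ/e^{j+1}\ZZ)^\times$, which has order $e^j$. So the powers of $\sigma$ act on $\mu_{e^{j+1}}$ as the maps $y\mapsto y\cdot(y^e)^i$, and every $i$ occurs. Consequently,
\begin{equation}\label{interp}
\text{the maps $S_j\to\overline{\FF}$ induced by $\FF[T]$ are the maps $y\mapsto y\,h(y^e)$, with $h\in\FF[Y]$.}
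\end{equation}
Let $y\in S_j$ and $\beta=y^e$. By (\ref{interp}), the submodule generated by $y$ is $V_y=y\,\FF(\beta)$. It is killed by $T^{e^j}-1$.

We claim that $V_y$ is simple. Let $o$ be the order of $\beta$. The $\sigma$-orbit of $y$ is $y\langle\beta\rangle$, which has $o$ elements, so $\sigma^o=1$ on $V_y$. Let $r$ be a prime factor of $o$. All prime factors of $o$ divide $e$, so $Q^{o/r}\equiv1$ modulo $eo/r$. The orbit of $y$ under $\sigma^{o/r}$ thus lies in $y\mu_r$. As it has $r$ elements, it equals $y\mu_r$ and its sum is zero. Therefore $\sum_{i<r}\sigma^{io/r}$ kills $V_y$. Since $r\neq p$, no eigenvalue $\lambda$ of $\sigma$ on $V_y$ satisfies $\lambda^{o/r}=1$. All eigenvalues are thus primitive $o$-th roots of unity, of degree $[\FF(\beta):\FF]=\dim V_y$. This proves the claim.

\medskip
\textit{Step 2: new positions for the points.} With $\beta$ as above, we have $\beta^{e^j}=1$ and $\beta^{e^{j-1}}\in S$, so that $\beta^{e^{j-1}}\neq1$. Hence $\beta$ has order at least $2^j$. The field $F=\FF(\beta)$ has more than $2^j$ elements. It contains an element of $S$, whose degree is divisible by $\ell-1$, so it contains $\mu_\ell$.

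Factor $Y^e-\beta=P_1\cdots P_r$ into irreducible polynomials over $F$, and put
\[
g_i(W)=\prod_{P_i(y')=0}(1+y'W)\in F[W].
\]
These polynomials are nonconstant, separable and pairwise coprime, of total degree $e$. Fix $c\in F^\times\setminus F^{\times\ell}$. By Weil's bound for multiplicative character sums \cite[Theorem 5.41]{LN}, the number of $z\in F$ with $g_i(z)\in cF^{\times\ell}$ for all $i$ is $\ell^{-r}|F|+O(e\sqrt{|F|})$. Since $r\leq e$, for $j$ large there is such a $z=z_\beta\neq0$ for every $\beta$.

If $P_i(y')=0$, then $g_i(z_\beta)$ is the norm of $1+y'z_\beta$ from $F(y')$ to $F$, and so is a power of $1+y'z_\beta$. It is not an $\ell$-th power in $F$, so its order is divisible by $\ell$. The same is then true of the order of $1+y'z_\beta$.

Make this choice for one $\beta$ in each Galois orbit, and extend it by conjugation. By the Chinese remainder theorem, there is an $h\in\FF[Y]$ with $h(\beta)=z_\beta$ for all $\beta$. By (\ref{interp}), there is a $u\in\FF[T]$ such that, for every $y\in S_j$,
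\begin{equation}\label{moved}
u(\sigma)y\neq0,\quad\text{and}\quad 1+u(\sigma)y\text{ is nonzero of order divisible by }\ell.
\end{equation}

\medskip
\textit{Step 3: an additive polynomial.} The ring $\FF[T]/(T^{e^j}-1)$ is a product of fields, and it acts on each simple module $V_y$ through one of its factors. By (\ref{moved}), $u$ is nonzero in these factors. So this ring has a unit $v$ with $v(\sigma)u(\sigma)y=y$ for all $y\in S_j$. Let $P$ be the polynomial attached to $v$ and $n$ by Lemma \ref{dirichlet}.

Let $y\in S_j$. The solutions of $P(\sigma)w=y$ are the elements $w=u(\sigma)y+w_0$ with $P(\sigma)w_0=0$. Suppose that $w_0\neq0$, and let $d$ be the degree of $w$. The element
\[
(\sigma^{e^j}-1)w=(\sigma^{e^j}-1)w_0
\]
is nonzero, because $P$ is prime to $T^{e^j}-1$. It is killed by $P(\sigma)$ and by $\sigma^d-1$. Thus $P$ divides $T^d-1$, and so $n$ divides $d$.

\medskip
\textit{Step 4: conclusion.} Let $n'$ be a power of $\ell$ such that $n$ divides $[\FF(\mu_{n'}):\FF]$, and put
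\[
\varphi(t)=\bigl(P(\sigma)(t^{n'}-1)\bigr)^{e^j}\in\FF[t].
\]
Let $t\in\overline{\FF}$ satisfy $\varphi(t)\in S$. Put $w=t^{n'}-1$ and $y=P(\sigma)w\in S_j$. If $w\neq u(\sigma)y$, then by Step 3 the degree of $w$, and hence that of $t$, is divisible by $n$. If $w=u(\sigma)y$, then $t^{n'}$ has order divisible by $\ell$, by (\ref{moved}). So $n'$ divides the order of $t$, the field $\FF(t)$ contains $\mu_{n'}$, and $n$ again divides the degree of $t$.
\end{proof}

\begin{cor}\label{localdegrees}
For every finite set $Z$ of closed points of $\PP^1_{\FF}$ and every $n\geq1$, there is a cover $\varphi$ such that $n$ divides the local degree $e(t/s)[\kappa(t):\kappa(s)]$ for all $s\in Z$ and $t\in\varphi^{-1}(s)$.
\end{cor}
\begin{proof}
Let $\psi(t)=\bigl(t+1/(t^q-t)\bigr)^n$. All ramification indices of $\psi$ above $\infty$ are divisible by $n$, and $\psi$ maps every rational point to $\infty$. Apply Proposition \ref{finitecover} to the set $\psi^{-1}(Z\setminus\{\infty\})$ and the integer $n\prod_{s\in Z}\deg s$, and compose the resulting cover with $\psi$.
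\end{proof}

\subsection{Proof of Theorem \ref{homog}}

Let $K_0=\FF(x)$. By Corollary \ref{localdegrees}, there is a tower of finite extensions $K_0\subset K_1\subset\cdots$, each $K_i$ being a rational function field over $\FF$, with the following property. At every place lying over a place of $K_0$ of degree at most $i$, the local degree of $K_{i+1}/K_i$ is divisible by $i!$. Replacing $K_{i+1}=\FF(t)$ by $\FF(t^{1/p})$ at each step, we may also assume that the union $K_\infty$ is perfect.

Let $E/K_\infty$ be a finite extension and $\gamma\in\br(E)$. For some $i$, the class $\gamma$ comes from a finite extension $E_i$ of $K_i$ contained in $E$. It has nonzero invariants at only finitely many places of the global field $E_i$. For $j$ large, all local degrees of $E_iK_j/E_i$ above these places are divisible by the orders of these invariants. The Albert--Brauer--Hasse--Noether theorem then gives $\gamma=0$. So $K_\infty$ is a perfect field of dimension at most one.

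Over such a field, every homogeneous space of a connected linear group has a rational point, by the theorems of Steinberg and Springer \cite[Chapitre III, \S\S2.3--2.4]{Ser}. Moreover, a connected linear group over a perfect field is unirational \cite[Theorem 18.2]{Bor}. Let $Y$ be a homogeneous space over $K_0$ that is birational to the generic fibre of $X\to\PP^1_{\FF}$. The orbit map of a $K_\infty$-point shows that $Y$ is unirational over $K_\infty$, and hence over some $K_j=\FF(t)$. We obtain inclusions of fields over $\FF$
\[
\FF(X)=K_0(Y)\subset K_j(Y)\subset\FF(t,z_1,\dots,z_r),
\]
where $t,z_1,\dots,z_r$ are algebraically independent. So $X$ is unirational.\qed

\end{document}
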